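\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title{Ancient Solutions of the K\"ahler Ricci Flow\\ and Anticanonical Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct and classify the ancient K\"ahler Ricci flows which emerge from the anticanonical model. More precisely, let $X$ be a compact K\"ahler manifold with semiample anticanonical bundle and anticanonical fibration $f:X\to B$. In every K\"ahler class, the ancient solutions whose backward limit currents are klt correspond bijectively to the twisted K\"ahler--Einstein metrics on $B$. After rescaling, they converge to the base in the Gromov--Hausdorff topology as time tends to $-\infty$. This is a backward counterpart of the Song--Tian theory of immortal solutions. It gives ancient solutions on every crepant resolution of a K-polystable Fano variety, and collapsed ones on every rational elliptic surface with reduced fibers.
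\end{abstract}
\tableofcontents

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of complex dimension $n$. A solution of the K\"ahler Ricci flow
\begin{equation}\label{krf}
\frac{\partial}{\partial s}\omega(s)=-\Ric(\omega(s))
\end{equation}
is \emph{ancient} if it is defined for all $s\in(-\infty,0]$. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $c_1=2\pi c_1(X)$. If $\kappa=[\omega(0)]$, then $[\omega(s)]=\kappa-sc_1$, so an ancient solution can exist only if $-K_X$ is nef.

Ancient solutions arise by rescaling flows near their singularities, and the self-similar ones have been studied intensively. Xu--Zhang \cite{XZ} proved that a Type I flow which blows down a divisor to a smooth point is modeled on the shrinker of Feldman--Ilmanen--Knopf \cite{FIK}. Conlon--Hallgren--Ma \cite{CHM} proved that noncollapsed singularities on surfaces are of Type I, and Jian--Song \cite{JS} obtained the Type I scalar curvature bound in all dimensions.

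Much less is known about ancient solutions which are not self-similar. They have been classified on the two-sphere \cite{DHS}, in real dimension three under a noncollapsing assumption \cite{Br,BDS}, and in the noncollapsed K\"ahler case with nonnegative bisectional curvature \cite{DZ,Li}. Compact examples come from torus bundles \cite{BKN,LW}, from unstable smooth solitons \cite{Kr}, and from gluing constructions in real dimension four. In the last direction, Brendle--Kapouleas \cite{BK} and Deruelle--Ozuch \cite{DO} produced ancient flows out of Einstein orbifolds.

For the opposite end of time there is a general theory. If $K_X$ is semiample, Song--Tian \cite{ST1,ST2} showed that every rescaled flow converges to a twisted K\"ahler--Einstein metric on the canonical model. The Calabi--Yau fibers were analyzed by Tosatti--Weinkove--Yang \cite{TWY}, and Gromov--Hausdorff convergence was proved by Lee--Tosatti--Zhang \cite{LTZ}. In this paper we develop the corresponding theory at $s=-\infty$. Here there is no Cauchy problem to solve, the maximum principle has the wrong sign, and existence depends on a stability condition.

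We assume that $-K_X$ is semiample. By the base point free theorem, this is automatic for ancient solutions whose volume grows like $|s|^n$. Let $f:X\to B\subset\PP^N$ be the fibration defined by $|-kK_X|$ for a sufficiently divisible $k$. The \emph{anticanonical model} $B$ is a normal projective variety of dimension $m\le n$, and the smooth fibers $X_b$ are Calabi--Yau. Let $\theta_B$ be $1/k$ times the Fubini--Study form, let $\theta=f^*\theta_B\in c_1$, and let $\mu$ be the smooth probability measure on $X$ with $\Ric(\mu)=\theta$. Let $B^\circ\subset B_{\rm reg}$ be the set of regular values of $f$, and put $X^\circ=f^{-1}(B^\circ)$.

A \emph{twisted K\"ahler--Einstein metric} on $B$ is a positive current $\omega_B=\theta_B+dd^cv$, with $v$ bounded, such that
\begin{equation}\label{ke}
\MA_B(v):=\frac{(\theta_B+dd^cv)^m}{\int_B\theta_B^m}=e^{-v}f_*\mu .
\end{equation}
On $B^\circ$ this gives $\Ric(\omega_B)=\omega_B+\omega_{WP}$, where $\omega_{WP}$ is the Weil--Petersson form. If $m=n$, it is the usual K\"ahler--Einstein equation on the Fano variety $B$.

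\begin{definition}
A positive current $\theta+dd^c\psi$ on $X$ is \emph{klt} if $e^{-\lambda\psi}\in L^1(\mu)$ for some $\lambda>1$. An ancient solution is \emph{klt at infinity} if every weak limit of $\omega(s)/|s|$ as $s\to-\infty$ is klt.
\end{definition}

This condition involves no curvature bound and no noncollapsing assumption. We prove the following theorem.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold with $-K_X$ semiample, and let $\kappa$ be any K\"ahler class. If an ancient solution with $[\omega(0)]=\kappa$ is klt at infinity, then
\[
\lim_{s\to-\infty}\frac{\omega(s)}{|s|}=f^*\omega_B
\]
for a twisted K\"ahler--Einstein metric $\omega_B$ on $B$. Conversely, every twisted K\"ahler--Einstein metric on $B$ is the limit of exactly one ancient solution with $[\omega(0)]=\kappa$.
\end{theorem}

When $m=0$, every ancient solution is Ricci-flat, since $R\ge0$ and $\int R\,\omega^n=0$. The statement is then Yau's theorem. From now on we assume $m\ge1$. The next result describes the solutions.

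\begin{theorem}\label{geom}
Let $\omega(s)$ be the ancient solution which emerges from $\omega_B$. Then $\omega_B$ is smooth on $B^\circ$, and the following hold as $s\to-\infty$.
\begin{enumerate}
\item The potentials of $\omega(s)/(1-s)$ converge uniformly, and in $L^1$ at a rate $|s|^{-c}$. The scalar curvature satisfies $0<R\le C/|s|$.
\item $(X,\omega(s)/|s|)$ converges in the Gromov--Hausdorff topology to the metric completion of $(B^\circ,\omega_B)$, which is compact.
\item If $m<n$ and $b\in B^\circ$, then $\omega(s)|_{X_b}$ converges, with uniform convergence of potentials, to the Ricci-flat metric in $\kappa|_{X_b}$. If $m=n$, then $\omega(s)/|s|$ converges smoothly on $X^\circ$, and Perelman's entropy is bounded below at all scales.
\item If $f$ contracts a rational curve, then $\sup_X|\Rm|\ge c>0$ for all $s$. In particular, the solution is of Type II.
\end{enumerate}
\end{theorem}

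In the stable case these solutions attract other flows. The Ding functional of $B$ is recalled in Section \ref{sec:base}.

\begin{theorem}\label{attract}
Suppose that the Ding functional of $B$ is coercive. Then $B$ has a twisted K\"ahler--Einstein metric, and every ancient solution with at least one klt backward limit is klt at infinity.

Suppose also that this metric is unique. Let $\omega_0\in\kappa$ be any K\"ahler form and let $\chi\in c_1$ be any smooth semipositive form. Then the solutions of \eqref{krf} with $\omega(-T)=\omega_0+T\chi$ converge as $T\to\infty$, smoothly on compact subsets of $X\times(-\infty,0]$, to the ancient solution of Theorem \ref{main}.
\end{theorem}

\begin{corollary}\label{examples}
Let $\kappa$ be any K\"ahler class on $X$, and consider ancient solutions with $[\omega(0)]=\kappa$ which are klt at infinity.
\begin{enumerate}
\item If $-K_X$ is nef and big, such a solution exists if and only if the Fano variety $B$ is K-polystable.
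\item Suppose that $X$ is projective, $H^1(X,\OO_X)=0$, $B=\PP^1$ and $-K_X\sim_{\mathbb Q}d\,X_b$. Put $\ell=\min_b\lct(X,X_b)$. There is exactly one such solution if $\ell>d/2$, and none if $\ell<d/2$.
\item On a rational elliptic surface with a section, there is exactly one such solution if all fibers are reduced, and none if there is a fiber of type $II^*$, $III^*$ or $IV^*$.
\end{enumerate}
\end{corollary}

Part 1 desingularizes every K\"ahler--Einstein Fano variety which has a projective crepant resolution. In the K\"ahler setting it removes the restrictions on the dimension and on the singularities in \cite{DO}, and Theorem \ref{main} adds uniqueness. Part 2 applies, for instance, to the blow-up of $\PP^3$ along the base curve of a general pencil of quartics, where the collapsing fibers are K3 surfaces. Part 3 gives Type II ancient solutions on $\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2$ which collapse to the base of the elliptic fibration. If $\kappa-Tc_1$ is the pull-back of a K\"ahler class under the blow-down of a $(-1)$-curve, such a solution ends at time $T$ in an FIK singularity, by \cite{CHM,XZ}.

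We do not classify the ancient solutions with non-klt limits, such as the King--Rosenau solution or nontrivial solitons. Nor do we treat the case where $-K_X$ is nef but not semiample.

\paragraph{Outline of the proof.}
The analytic part has three steps. First, a barrier argument shows that a solution which is klt at infinity has bounded normalized potentials $u_t$, where $t=-\log(1-s)$.

Second, we associate with $u_t$ a potential $u_t^\flat$ on $B$ whose Monge--Amp\`ere measure is the push-forward of that of $u_t$. We prove $\|u_t-u_t^\flat\|_{L^1}\le Ce^{ct}$. It follows that the Ding functional of $u_t^\flat$ decreases along the flow, up to exponentially small errors. A solution which comes from the minimum of this functional can therefore dissipate only an exponentially small amount of energy. This gives both existence and exponential convergence.

Third, we show that the heat flow of the collapsing metrics converges to the heat flow of $\omega_B$. The first eigenvalue of $\omega_B$ is at least one, which compensates for the wrong sign in the maximum principle. Hence two solutions near $\omega_B$ separate more slowly than any exponential, and uniqueness follows. The convergence of heat flows also gives the convergence of distances.

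The algebraic part relates the existence of $\omega_B$ to log canonical thresholds.

\section{Preliminaries}

\subsection{K\"ahler Ricci flow}

Fix a K\"ahler form $\omega_0\in\kappa$. Put $t=-\log(1-s)\le0$ and $\omega_t=e^t\omega(s)$, so that $\partial_t\omega_t=\omega_t-\Ric(\omega_t)$. Then $\omega_t=\theta_t+dd^cu_t$, where
\[
\theta_t=(1-e^t)\theta+e^t\omega_0 .
\]
These reference forms satisfy
\begin{equation}\label{affine}
\theta_t=e^{t-t'}\theta_{t'}+(1-e^{t-t'})\theta .
\end{equation}
Let $V_t=\int_X\theta_t^n$ and $\MA_t(u)=(\theta_t+dd^cu)^n/V_t$. The volume $V_t$ is comparable to $e^{(n-m)t}$, and $\dot V_t/V_t$ is bounded. The flow becomes
\begin{equation}\label{flow}
\MA_t(u)=e^{h}\mu,\qquad h=\dot u-u .
\end{equation}
The metrics determine $u$ up to adding a constant multiple of $e^t$, which does not change $h$. For smooth initial data at time $a<0$, the solution exists on $[a,0]$ by \cite{TZ}.

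We write $\Delta=\tr_{\omega_t}dd^c$, $\square=\partial_t-\Delta$ and $R=\tr_{\omega_t}\Ric(\omega_t)$. Then
\begin{equation}\label{heq}
\begin{gathered}
\Ric(\omega_t)=\theta-dd^ch,\qquad \dot h=n-R-\dot V_t/V_t,\\
\square h=n-\dot V_t/V_t-\tr_{\omega_t}\theta .
\end{gathered}
\end{equation}
Since $\square R=|\Ric|^2-R$, we have $R\ge-n/(t-a)$ for a solution starting at time $a$. The condition $R\ge0$ is preserved, and it holds on every ancient solution. If $\square w=0$, then $\square|\partial w|^2\le0$ and $\square w^2=-2|\partial w|^2$. Hence
\begin{equation}\label{grad}
|\partial w|^2(t)\le\frac{\sup w^2(a)}{2(t-a)} .
\end{equation}

Throughout, $C$ may depend on $X$, $\omega_0$ and the constants in the hypotheses, but not on time. Positive exponents, denoted by $c$, may decrease from line to line. Unless stated otherwise, $L^p$ norms on $X$ are taken with respect to $\mu$.

\subsection{Monge--Amp\`ere estimates}

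\begin{lemma}\label{MA}
The following hold uniformly for $t\le0$.
\begin{enumerate}
\item If $\MA_t(u)=F\mu$ and $\|F\|_{L^p}\le A$ for some $p>1$, then $\osc u\le C$.
\item If $u,w$ are $\theta_t$-psh, $|u|,|w|\le A$ and $\MA_t(u)\le A\mu$, then
\[
\sup(w-u)\le C\|(w-u)_+\|_{L^1}^{c}.
\]
\item If $u,w$ are $\theta_t$-psh and $|u|,|w|\le A$, then
\[
\inf_{b\in\mathbb R}\|u-w-b\|_{L^1}\le C\,I(u,w)^c,
\]
where $I(u,w)=\int_X(u-w)(\MA_t(w)-\MA_t(u))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is the uniform version of Ko\l odziej's estimate, proved in \cite{EGZ2,DP}.

Part 2 follows by a standard argument. Let $r=\|(w-u)_+\|_{L^1}^{1/2}$, which we may assume to be small and positive. Let $U=\{w-u>r\}$ and $\delta=\mu(U)\le r$. If $\delta=0$, then $w\le u+r$ everywhere. Otherwise, solve
\[
\MA_t(\psi)=(\delta^{-1/2}1_U+1-\delta^{1/2})\mu,\qquad\sup\psi=0 .
\]
By part 1, $\psi\ge-C$. Put $\eta^n=2A\delta^{1/2}$ and $g=(1-\eta)w+\eta\psi-r-\eta A$. The set $\{u<g\}$ is contained in $U$, and on it $\MA_t(g)\ge2A\mu$. By the comparison principle it has measure zero. Thus $g\le u$, which gives $w-u\le r+C\eta$.

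For part 3 we use B\l ocki's integration by parts inequality \cite{Bl}, \cite[Section 5]{BBGZ}: for every $\theta_t$-psh function $\psi$ with $|\psi|\le A'$,
\[
\Big|\int_X(u-w)(\MA_t(\psi)-\MA_t(u))\Big|\le C(n,A,A')\,I(u,w)^{c(n)} .
\]
Apply it with $\MA_t(\psi)=\mu$, and with $\MA_t(\psi)=(1+g)\mu$, where $|g|\le1$ and $\int g\,d\mu=0$. In both cases $\psi$ is uniformly bounded by part 1. Subtracting, and taking the supremum over $g$, gives the claim.
\end{proof}

\subsection{The anticanonical model}\label{sec:base}

The $\theta$-psh functions on $X$ are the pull-backs of the $\theta_B$-psh functions on $B$, and we identify the two. The measure $f_*\mu$ has an $L^p$ density for some $p>1$ \cite{ST2}. Therefore, for every probability measure $\eta\le Af_*\mu$, the equation $\MA_B(v)=\eta$ has a bounded solution, unique up to a constant \cite{EGZ1}. This solution is continuous, and it is a uniform limit of smooth $\theta_B$-psh functions \cite{EGZ1,CGZ}. Lemma \ref{MA} holds on $B$, with $f_*\mu$ in place of $\mu$.

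For bounded $\theta_B$-psh functions, let
\[
E(v)=\frac{1}{(m+1)\int_B\theta_B^m}\sum_{j=0}^m\int_Bv\,(\theta_B+dd^cv)^j\wedge\theta_B^{m-j}.
\]
This functional is concave, so
\begin{equation}\label{concave}
E(v')-E(v)\ge\int_B(v'-v)\MA_B(v').
\end{equation}
The \emph{Ding functional} is
\[
\DD(v)=\LL(v)-E(v),\qquad\LL(v)=-\log\int_Xe^{-v}\,d\mu .
\]
It is invariant under adding constants. It is \emph{coercive} if $\DD(v)\ge\delta(\sup v-E(v))-C$ for some $\delta>0$.

Along a bounded geodesic of $\theta_B$-psh functions, $E$ is affine. The pull-back of the geodesic is a positively curved family of metrics on $-K_X$, so $\LL$ is convex by Berndtsson's theorem (\cite{Bern}; see \cite{Cao} for singular metrics in the K\"ahler setting). As in \cite{BBGZ,Bern}, this gives the following.

\begin{lemma}\label{min}
Every solution of \eqref{ke} minimizes $\DD$.
\end{lemma}

Finally, fix a collection $\sigma$ of sections of a power of $\OO_B(1)$ whose common zero set is $B\setminus B^\circ$. We write $|\sigma|$ for its Fubini--Study norm.

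\section{Analytic part}

\subsection{A priori estimates}

The second barrier below is of the type used in \cite{GZ} to regularize singular initial data.

\begin{lemma}\label{barrier}
Let $u$ solve \eqref{flow} on $[a,a+L]\subset(-\infty,0]$.
\begin{enumerate}
\item If $|u_a|\le A$, then $|u|\le C(A,L)$ on $[a,a+L]$.
\item For every $\lambda>1$ there is a value $L=L(\lambda)$ for which
\[
\int_Xe^{-\lambda(u_a-\sup u_a)}d\mu\le A\quad\Longrightarrow\quad\osc u_{a+L}\le C(\lambda,A).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\MA_{t'}(\psi_{t'})=\mu$ and $\sup\psi_{t'}=0$. These functions are uniformly bounded. The function $w=e^{t-t'}\psi_{t'}$ satisfies $\dot w-w=0$. By \eqref{affine}, $\theta_t+dd^cw$ is at least $e^{t-t'}(\theta_{t'}+dd^c\psi_{t'})$ when $t\le t'$, and at most this form when $t\ge t'$. Take $t'=a+L$ and $t'=a$ respectively. After adding bounded functions of $t$, we obtain a subsolution below $u_a$ and a supersolution above $u_a$. This proves part 1.

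For part 2, normalize $\sup u_a=0$. Fix $p\in(1,\lambda)$ and put
\[
\beta=p-(p-1)e^{t-a},\qquad L=\log\frac p{p-1}.
\]
Then $\beta$ decreases from $1$ to $0$, $\dot\beta-\beta=-p$, and $\theta_t=\beta\theta_a+(1-\beta)\theta_{a+L}$. Let $\psi$ solve $\MA_{a+L}(\psi)=\mathrm{const}\cdot e^{-pu_a}\mu$ with $\sup\psi=0$. By Lemma \ref{MA}, $\psi\ge-C$. The function $w=\beta u_a+(1-\beta)\psi-b(t)$ satisfies
\[
\dot w-w\le-pu_a-(\dot b-b),\qquad\MA_t(w)\ge C^{-1}(1-\beta)^ne^{-pu_a}\mu .
\]
So $w$ is a subsolution if $\dot b-b=\log C-n\log(1-\beta)$. The solution with $b(a)=0$ is bounded, and hence $u_{a+L}\ge-C$. The upper bound follows from the supersolution in part 1, which uses only $\sup u_a$.
\end{proof}

We say that a solution is \emph{$A$-bounded} on a time interval if $\osc u_t\le A$, $|h|\le A$ and $R\ge-A$ there.

\begin{lemma}\label{est}
Suppose that $\osc u_t\le A$ on $[a-1,b+1]\subset(-\infty,0]$. Then, with constants independent of $a$ and $b$, the following hold on $[a,b]$.
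\begin{enumerate}
\item The solution is $C$-bounded, and $|R|+\tr_{\omega_t}\theta\le C$.
\item With $p=4n/(2n-1)$, every smooth function $w$ satisfies
\[
\|w\|_{L^p}^2\le C\int_X(|\partial w|_{\omega_t}^2+w^2)\,d\mu .
\]
\item The diameter is at most $C$, and every $\omega_t$-ball of radius $r\le1$ has $\mu$-measure at least $C^{-1}r^{4n}$.
\item If $w\ge0$ and $\square w\le0$, then $\sup w(t+\tau)\le C_\tau\|w(t)\|_{L^1}$ for $0<\tau\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On any interval of length two, we can add a multiple of $e^t$ so that $|u|\le C$, by Lemma \ref{barrier}. Then the time integrals of $h=\dot u-u$ over subintervals are bounded. Away from the initial time $R\ge-C$, so $\dot h\le C$ by \eqref{heq}. Comparing $h(t)$ with its averages over $[t-\frac14,t]$ and $[t,t+\frac14]$ gives $|h|\le C$.

The parabolic Schwarz lemma gives $\square\log\tr_{\omega_t}\theta\le C\tr_{\omega_t}\theta$. By \eqref{heq}, the maximum principle applied to $(t-t_0)\log\tr_{\omega_t}\theta+Kh$, with $K$ large, bounds $\tr_{\omega_t}\theta$. The estimates of Song--Tian \cite{ST3} for $|\partial h|^2$ and $\Delta h$ use only \eqref{heq} and the bounds for $h$ and $\tr_{\omega_t}\theta$. Applied with a cut-off in time, they give $|R|\le C$.

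Part 2 is a case of the Sobolev inequalities of \cite{GPSS,GT}, and we give a short proof. Integrals and norms are taken with respect to $e^h\mu$, which is comparable to $\mu$. Let $g\ge0$ be smooth with $\|g\|_{L^{2n}}\le1$, and solve $\MA_t(\varphi)=\gamma(1+g)^ne^h\mu$, where $2^{-n}\le\gamma\le1$. By Lemma \ref{MA}, $\psi=\varphi-u$ has bounded oscillation. The arithmetic--geometric mean inequality gives $\Delta\psi\ge\frac n2g-n$. On the other hand,
\[
\int e^\psi w^2\Delta\psi=-\int e^\psi\big(w^2|\partial\psi|^2+2w\operatorname{Re}\langle\partial\psi,\partial w\rangle\big)\le\int e^\psi|\partial w|^2 .
\]
Thus $\int gw^2\le C\int(|\partial w|^2+w^2)$, and part 2 follows by duality.

Parts 3 and 4 are the usual consequences of part 2. For part 4 we use Moser iteration and the bound $|\dot h|\le C$.
\end{proof}

\subsection{Descent to the base and the Ding functional}

Let $u$ be a smooth K\"ahler potential for $\theta_t$. We define a $\theta_B$-psh function $u^\flat$ by
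\[
\MA_B(u^\flat)=f_*\MA_t(u),\qquad\int_X(u-u^\flat)\,d\mu=0 .
\]

\begin{proposition}\label{descent}
If $\MA_t(u)\le A\mu$, then $\|u-u^\flat\|_{L^1}\le Ce^{ct}$.
\end{proposition}

\begin{proof}
Normalize $\sup u=0$. Then $u$ and $u^\flat$ are uniformly bounded. Put $\omega^\flat=\theta+dd^cu^\flat$ and $w=(1-e^t)u^\flat$, so that
\[
\theta_t+dd^cw=(1-e^t)\omega^\flat+e^t\omega_0 .
\]
Let $\eta=\MA_t(u)$, and let $\eta'$ be the probability measure proportional to $(\omega^\flat)^m\wedge\omega_0^{n-m}$. Since $(\omega^\flat)^{m+1}=0$, the binomial formula gives $\MA_t(w)=\eta'+O(e^t)$ in total variation. Neither $\eta$ nor $\eta'$ charges $X\setminus X^\circ$, and $f_*\eta'=\MA_B(u^\flat)=f_*\eta$.

Let $\bar u$ be the function on $B^\circ$ obtained by averaging $u$ over the fibers with respect to $\omega_0^{n-m}$. Then $\int u\,d\eta'=\int\bar u\,d\eta'=\int\bar u\,d\eta$, and $\int w\,d\eta'=\int w\,d\eta$. Hence
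\begin{equation}\label{I}
I(u,w)=\int_X(\bar u-u)\,d\eta+O(e^t).
\end{equation}
If $m=n$, the integral vanishes. Suppose that $m<n$, and let $r>0$ be small. By \L ojasiewicz's inequality, $\mu(\{|\sigma|<r\})\le Cr^c$, and on $\{|\sigma|\ge r\}$ the $m$-th singular value of $df$ is at least $r^K$. Here $K$ is a fixed exponent, which we enlarge when necessary. In particular, $\mu\le r^{-K}\theta^m\wedge\omega_0^{n-m}$ on this set.

The smooth fibers all have the same $\omega_0$-volume. By the implicit function theorem, a fiber in $\{|\sigma|\ge r\}$ is covered by at most $r^{-K}$ coordinate balls of radius at least $r^K$, with overlaps of comparable size, on which $\omega_0$ is uniformly equivalent to the Euclidean metric. The fiber is connected, so chaining the Euclidean Poincar\'e inequalities bounds its Poincar\'e constant by $r^{-K}$.

The restriction of $u$ to a fiber is bounded and $e^t\omega_0$-psh. Integration by parts shows that its Dirichlet energy for $\omega_0$ is at most $Ce^t$. Therefore
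\[
\int_X|u-\bar u|\,d\eta\le Cr^{-K}e^{t/2}+Cr^c .
\]
Taking $r=e^{t/(4K)}$ in this estimate, we get $I(u,w)\le Ce^{ct}$ from \eqref{I}. Lemma \ref{MA}(3) completes the proof.
\end{proof}

\begin{proposition}\label{ding}
If a solution is $A$-bounded on $[t_1,t_2]$, then
\[
\DD(u^\flat_{t_2})+C^{-1}\int_{t_1}^{t_2}\|\dot u-\LL(u)\|_{L^2}^2\,dt\le\DD(u^\flat_{t_1})+Ce^{ct_2},
\]
where $C$ does not depend on $t_2-t_1$.
\end{proposition}

\begin{proof}
The error terms form a geometric series, so we may assume $t_2-t_1\le1$. Adding a multiple of $e^t$ changes neither side, so we may also assume $|u|+|\dot u|\le C$. Since $\dot h\le C$ and $h$ is bounded,
\begin{equation}\label{BV}
\int_{t_1}^{t_2}\|\dot h\|_{L^1}\,dt\le C .
\end{equation}
Let $\varepsilon=e^{ct_2}$, with $c$ as in Proposition \ref{descent}. Divide $[t_1,t_2]$ into at most $2\varepsilon^{-1/2}$ intervals $[\tau,\tau']$ of length at most $\varepsilon^{1/2}$. By \eqref{concave}, the definition of $u^\flat$ and Proposition \ref{descent},
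\begin{align*}
E(u^\flat_{\tau'})-E(u^\flat_\tau)&\ge\int_X(u_{\tau'}-u_\tau)\,e^{h_{\tau'}}d\mu-C\varepsilon\\
&\ge\int_\tau^{\tau'}\!\!\int_X\dot u\,e^{h}\,d\mu\,dt-C\varepsilon^{1/2}\int_\tau^{\tau'}\|\dot h\|_{L^1}dt-C\varepsilon .
\end{align*}
We sum over the intervals and use \eqref{BV}. The total error is $O(\varepsilon^{1/2})$.

Next, $\LL(u^\flat)=\LL(u)+O(\varepsilon)$ and $\frac d{dt}\LL(u)=\int\dot u\,d\mu_u$, where $\mu_u=e^{\LL(u)-u}\mu$. Put $g=\dot u-\LL(u)$. Then $e^h\mu=e^g\mu_u$, and both $\mu_u$ and $e^g\mu_u$ are probability measures. Thus
\[
\DD(u^\flat_{t_2})-\DD(u^\flat_{t_1})\le-\int_{t_1}^{t_2}\!\!\int_Xg(e^g-1)\,d\mu_u\,dt+C\varepsilon^{1/2}.
\]
Since $g$ is bounded, $g(e^g-1)\ge C^{-1}g^2$.
\end{proof}

\subsection{Heat flow and the spectral gap}

Fix a solution $v$ of \eqref{ke}, and put $\nu=\MA_B(v)$. Fix $L>0$. We say that solutions $u^i$ on $[a_i-2,a_i+L+2]$ \emph{converge to $v$} if
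\[
a_i\to-\infty,\qquad\sup_t\osc(u^i_t-v)\to0 .
\]
In this subsection, time is measured from $a_i$. Lemma \ref{est} applies on $[-1,L+1]$, with constants independent of $i$ and $L$. We denote the metrics by $\omega^i_t$.

\begin{lemma}\label{conv}
If $u^i$ converges to $v$, then the following hold for $t\in[0,L]$.
\begin{enumerate}
\item The current $\omega_B$ is a smooth K\"ahler metric on $B^\circ$, and $h^i\to-v$ uniformly on $X\times[0,L]$.
\item For every smooth $(1,1)$-form $\beta$ with compact support in $B^\circ$, the functions $\tr_{\omega^i_t}f^*\beta$ are uniformly bounded, and
\[
f_*\big((\tr_{\omega^i_t}f^*\beta)\,e^{h^i}\mu\big)\longrightarrow(\tr_{\omega_B}\beta)\,\nu\quad\text{weakly}.
\]
\item Suppose that $|w_i|\le C$ and $|\partial w_i|_{\omega^i_t}\le\Lambda$. Then a subsequence converges, in $L^1$ and locally uniformly on $X^\circ$, to a function $w$ on $B^\circ$ with $|\partial w|_{\omega_B}\le\Lambda$.
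\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $\theta\le C\omega^i_t$ passes to the limit and gives $\theta_B\le C\omega_B$. Together with \eqref{ke}, it shows that $\omega_B$ is locally uniformly equivalent to $\theta_B$ on $B^\circ$. So $v$ is smooth there, by \cite{Wa} and Schauder theory.

The average of $h^i=\dot u^i-u^i$ over $[t,t+\tau]$ equals $-v+\mathrm{const}+o(1)/\tau$. Since $|\dot h^i|\le C$, it differs from $h^i_t$ by $O(\tau)$. Both $e^{h^i}\mu$ and $e^{-v}\mu$ have mass one, so $h^i\to-v$ uniformly.

The bound in part 2 follows from $\theta\le C\omega^i_t$. Since $\beta$ is arbitrary, it suffices to prove that the total integrals converge. Write $\omega=\omega^i_t$, $V=V_{a_i+t}$ and $\varepsilon=e^{a_i+t}$. The form $\omega'=(1-\varepsilon)f^*\omega_B+\varepsilon\omega_0$ satisfies $\omega-\omega'=dd^c\psi$ with $\sup|\psi|\to0$. Hence
\[
\frac1V\int_X f^*\beta\wedge(\omega^{n-1}-\omega'^{\,n-1})=\frac1V\sum_{j=0}^{n-2}\int_X\psi\,f^*dd^c\beta\wedge\omega^j\wedge\omega'^{\,n-2-j}.
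\]
The form $dd^c\beta$ is dominated by $C\theta_B^2$, and $\int\theta^2\wedge\omega^j\wedge\omega'^{\,n-2-j}\le CV$ by a computation in cohomology. So the right side tends to zero. The binomial formula gives
\[
\frac nV\int_Xf^*\beta\wedge\omega'^{\,n-1}\longrightarrow\frac{m\int_B\beta\wedge\omega_B^{m-1}}{\int_B\theta_B^m}=\int_B\tr_{\omega_B}\beta\,d\nu .
\]

In part 3 we have $\sqrt{-1}\partial w_i\wedge\bar\partial w_i\le\Lambda^2\omega^i_t$. Thus $w_i$ is bounded in $W^{1,2}(X,\omega_0)$, and a subsequence converges in $L^2$. By lower semicontinuity, the limit satisfies $\sqrt{-1}\partial w\wedge\bar\partial w\le\Lambda^2f^*\omega_B$. So $w$ is constant on the smooth fibers and has the stated gradient bound.

An $\omega^i_t$-ball of radius $r$ has measure at least $C^{-1}r^{4n}$, and $f$ maps it into a Fubini--Study ball of radius $Cr$. Therefore, on a compact subset of $X^\circ$ and for small $r$,
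\[
|w_i-w|\le Cr+Cr^{-4n}\|w_i-w\|_{L^1}.
\]
This proves the local uniform convergence.
\end{proof}

Since $v$ is bounded, $B\setminus B^\circ$ has zero capacity. That is, the usual cut-off functions $\chi_j\in C_c^\infty(B^\circ)$ built from $\log(-\log|\sigma|)$ increase to $1$ and satisfy $\int|\partial\chi_j|^2_{\omega_B}d\nu\to0$. Let $P_t$ be the heat semigroup associated with the closure of the form $\int|\partial w|^2_{\omega_B}d\nu$ on $C_c^\infty(B^\circ)$. The domain of this form contains all bounded functions with bounded gradient, and $P_t1=1$.

\begin{lemma}\label{gap}
For $F\in L^2(\nu)$, we have $\|P_tF-\int F\,d\nu\|_{L^2(\nu)}\le e^{-t}\|F\|_{L^2(\nu)}$.
\end{lemma}

\begin{proof}
Let $w\in C_c^\infty(B^\circ)$ be real. The Zariski open set $X^\circ$ carries a complete K\"ahler metric. On it, $e^{-v}\mu$ is a smooth metric on $-K_X$ with semipositive curvature $f^*\omega_B$. We regard $\bar\partial f^*w$ as an $(n,1)$-form with values in $-K_X$. Demailly's $L^2$ theorem \cite[Th\'eor\`eme 4.1]{Dem} gives a function $g$ with
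\[
\bar\partial g=\bar\partial f^*w,\qquad\int_X|g|^2e^{-v}d\mu\le\int_B|\partial w|^2_{\omega_B}d\nu .
\]
The $L^2$ holomorphic function $f^*w-g$ extends to $X$, so it is constant. Hence the variance of $w$ is at most $\int|\partial w|^2_{\omega_B}d\nu$. This is the required spectral gap.
\end{proof}

Let $P^i_tF$ denote the solution of $\square w=0$ along $\omega^i_t$ with $w(0)=F$.

\begin{proposition}\label{heat}
Let $u^i$ converge to $v$. Let $F_i$ be uniformly bounded smooth functions on $X$ such that $f_*(F_ie^{-v}\mu)\to F\nu$ weakly. Then, for $0<t\le L$,
\[
P^i_tF_i\longrightarrow P_tF
\]
in $L^1$ and locally uniformly on $X^\circ$.
\end{proposition}

\begin{proof}
Put $w_i=P^i_tF_i$. For $\varphi\in C_c^\infty(B^\circ)$,
\begin{equation}\label{weak}
\frac d{dt}\int_Xw_i\varphi\,e^{h^i}d\mu=\int_Xw_i(\Delta\varphi)\,e^{h^i}d\mu+\int_Xw_i\varphi\,\partial_t(e^{h^i})\,d\mu .
\end{equation}
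The right side is bounded, so these pairings are equicontinuous in $t$. Combine this with \eqref{grad} and Lemma \ref{conv}(3). Along a subsequence, $w_i(t)$ converges for every $t>0$, in the stated sense, to a bounded function $w(t)$ on $B^\circ$ with bounded gradient.

By Lemma \ref{conv}(2), the first term on the right of \eqref{weak} converges to $\int w\,\Delta_{\omega_B}\varphi\,d\nu$. The functions $\partial_t(e^{h^i})$ are bounded, and they converge weakly to zero on $X\times[0,L]$ by Lemma \ref{conv}(1). Since $w_i$ converges strongly, the time integral of the second term tends to zero.

Thus $w$ solves the heat equation on $B^\circ$, and $w(t)\to F$ weakly as $t\to0$. For $t>0$ it lies in the domain of the Dirichlet form, so $w(t)=P_{t-\tau}w(\tau)$ for $0<\tau<t$. Letting $\tau\to0$ gives $w(t)=P_tF$. The limit does not depend on the subsequence.
\end{proof}

\begin{proposition}\label{growth}
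There is a constant $C_0$ with the following property. For every $L\ge2$ there is $\delta>0$ such that, if $a\le-1/\delta$ and two solutions satisfy $\osc(u_t-v)\le\delta$ and $\osc(u'_t-v)\le\delta$ on $[a-2,a+L+2]$, then
\[
\osc(u_{a+L}-u'_{a+L})\le C_0\osc(u_a-u'_a).
\]
\end{proposition}

\begin{proof}
Let $u^i$ converge to $v$, and let $|F_i|\le1$. Put $b_i=\int F_ie^{-v}d\mu$. Passing to subsequences in Proposition \ref{heat} and using Lemma \ref{gap}, we get
\[
\limsup_i\|P^i_{L-1}F_i-b_i\|_{L^1}\le Ce^{-L}.
\]
By Lemma \ref{est}(4), $\limsup_i\sup|P^i_LF_i-b_i|\le Ce^{-L}$, where $C$ is independent of $L$. Consequently, if $\delta$ is small, the heat operators $P$ and $P'$ of the two solutions from time $a$ to time $a+L$ satisfy
\begin{equation}\label{mix}
\sup\Big|PF-\int Fe^{-v}d\mu\Big|+\sup\Big|P'F-\int Fe^{-v}d\mu\Big|\le C_0e^{-L}\osc F
\end{equation}
for all smooth $F$.

Put $w=e^{a-t}(u-u')$. By \eqref{flow} and the concavity of $\log\det$,
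\[
\Delta_{\omega_t}w\le\dot w\le\Delta_{\omega'_t}w .
\]
Thus $Pw_a\le w_{a+L}\le P'w_a$, and \eqref{mix} gives $\osc w_{a+L}\le C_0e^{-L}\osc w_a$.
\end{proof}

\section{Algebraic part}

This section collects criteria for solving \eqref{ke}. They are versions of results of Tian, Berman \cite{Berm1} and Berndtsson \cite{Bern}. The corresponding algebraic stability of Calabi--Yau fibrations was studied by Hattori \cite{Hat}.

\subsection{Coercivity and uniqueness}

Let $\alpha(X)$ be the supremum of all $a>0$ for which $\int e^{-a(v-\sup v)}d\mu$ is bounded uniformly over all $\theta$-psh functions $v$.

\begin{proposition}\label{alpha}
If $\alpha(X)>m/(m+1)$, then $\DD$ is coercive.
\end{proposition}

\begin{proof}
Choose $a$ with $m/(m+1)<a<\min(\alpha(X),1)$, and put $\lambda=a(m+1)/m>1$. Let $v$ be bounded with $\sup v=0$. Put $Z=\int e^{-\lambda v}d\mu$, and solve $\MA_B(w)=\eta:=Z^{-1}e^{-\lambda v}f_*\mu$ with $\sup w=0$. Jensen's inequality and $E(w)\le\frac1{m+1}\int w\,d\eta$ give
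\[
\int\log\frac{\eta}{f_*\mu}\,d\eta\ge-a\int w\,d\eta-C\ge\lambda\Big(E(w)-\int w\,d\eta\Big)-C .
\]
The left side equals $-\log Z-\lambda\int v\,d\eta$. By \eqref{concave}, $-\log Z\ge\lambda E(v)-C$. Write $1=(1-\varepsilon)\lambda+\varepsilon a$ with $0<\varepsilon<1$. H\"older's inequality gives $\LL(v)\ge(1-\varepsilon a)E(v)-C$, so $\DD(v)\ge-\varepsilon aE(v)-C$.
\end{proof}

For $M>0$, let $\mathcal K_M$ be the set of $\theta_B$-psh functions with $\sup v=0$ and $E(v)\ge-M$. It is compact in $L^1$, and its elements have zero Lelong numbers on a resolution of $B$ \cite{BBEGZ}. Since $f_*\mu$ has an $L^p$ density, $e^{-\lambda v}\in L^1(\mu)$ for all $\lambda>0$ and $v\in\mathcal K_M$.

We will also use the theorem of Demailly--Koll\'ar \cite{DK}. If quasi-psh functions $\psi_i$, with a common lower bound for $dd^c\psi_i$, converge in $L^1$ to $\psi$, and $e^{-\lambda'\psi}\in L^1$ for some $\lambda'>\lambda$, then $\int e^{-\lambda\psi_i}d\mu$ is bounded for large $i$.

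\begin{proposition}\label{uniqueKE}
If $X$ is projective, $H^1(X,\OO_X)=0$ and $\DD$ is coercive, then \eqref{ke} has at most one solution.
\end{proposition}

\begin{proof}
The functional $\LL$ is affine along the geodesic joining two solutions. By \cite[Theorem 1.2]{Bern}, the two currents differ by an element of $\operatorname{Aut}^0(X)$. This linear algebraic group acts on $B$ through a connected algebraic subgroup $G\subset PGL(N+1)$, and it preserves the set of twisted K\"ahler--Einstein metrics.

By Lemma \ref{min} and coercivity, all solutions lie in some $\mathcal K_M$ after adding constants. So they have uniformly bounded oscillation, by Lemma \ref{MA}(1) on $B$. It follows that $\log(|gx|/|x|)$ has bounded oscillation on $B$, uniformly for $g\in G$. Since $B$ spans $\PP^N$, we get $\|g\|\le C|gx|/|x|$ on $B$. Applying this to $g^{-1}$ at the point $gx$ gives $\|g\|\|g^{-1}\|\le C$. Thus $G$ is bounded, and hence trivial.
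\end{proof}

\subsection{Fibrations over the projective line}

\begin{proposition}\label{curve}
Suppose that $B=\PP^1$ and $-K_X\sim_{\mathbb Q}d\,X_b$, and put $\ell=\min_b\lct(X,X_b)$. If $\ell>d/2$, then $\DD$ is coercive. If $\ell<d/2$, then $\DD$ is unbounded below.
\end{proposition}

\begin{proof}
For $b\in\PP^1$, let $g_b$ be the $\theta_B$-psh function with $\sup g_b=0$ whose current is concentrated at $b$. Near $b$ it equals $d\log|z-b|^2+O(1)$. Up to a constant, every $\theta_B$-psh function is an average of the functions $g_b$. If $ad<\ell$, then $\int e^{-ag_b}d\mu$ is bounded uniformly in $b$, by \cite{DK}. By Jensen's inequality, $\alpha(X)\ge\ell/d$. So the first assertion follows from Proposition \ref{alpha}.

If $\ell<d/2$, choose $b$ and $a<1/2$ with $\int e^{-ag_b}d\mu=\infty$, and fix $a'\in(a,1/2)$. There are arbitrarily large $M$ with $\mu(\{g_b<-M\})\ge e^{-a'M}$. For $v=\max(g_b,-M)$ we have $\LL(v)\le-(1-a')M$ and $E(v)=-M/2+O(1)$. Hence $\DD(v)\le(a'-\frac12)M+O(1)$.
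\end{proof}

\section{The Proof of Main Theorems}

\subsection{The correspondence}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: convergence.} Let $u$ be an ancient solution which is klt at infinity. The functions $u_t-\sup u_t$ form a precompact subset of $L^1$. By the theorem of Demailly--Koll\'ar, there are $\lambda>1$ and $A$ such that $\int e^{-\lambda(u_t-\sup u_t)}d\mu\le A$ for all $t\ll0$. By Lemma \ref{barrier}(2), $\osc u_t$ is bounded. By Lemma \ref{est}, the solution is $C$-bounded on $(-\infty,-1]$.

The function $D(t)=\DD(u^\flat_t)$ is therefore bounded. By Proposition \ref{ding}, it has a limit as $t\to-\infty$, and there are $t_i\to-\infty$ at which $\dot u-\LL(u)\to0$ in $L^2$. After passing to a subsequence, $u_{t_i}-\LL(u_{t_i})$ converges in $L^1$ to a bounded $\theta$-psh function $v$. By Proposition \ref{descent} and Lemma \ref{MA}(2) on $B$, the functions $u^\flat_{t_i}-\LL(u_{t_i})$ converge to $v$ uniformly. Now
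\[
\MA_B(u^\flat)=f_*\big(e^{\dot u-\LL(u)}\,e^{-(u-\LL(u))}\mu\big),
\]
so $v$ solves \eqref{ke}. By Lemma \ref{min}, $\lim_{t\to-\infty}D(t)=\min\DD$.

Since $D(t)\ge\min\DD$, Proposition \ref{ding} gives
\[
\int_{-\infty}^t\|\dot u-\LL(u)\|^2_{L^2}\,dt'\le Ce^{ct}.
\]
Apply the Cauchy--Schwarz inequality on unit time intervals and sum. We obtain constants $b_t$ with
\begin{equation}\label{rate}
\|u_t-b_t-v\|_{L^1}\le Ce^{ct}.
\end{equation}
Lemma \ref{MA}(2), with $w=(1-e^t)v$, gives
\begin{equation}\label{lower}
u_t-b_t\ge v-Ce^{ct}.
\end{equation}
Since $v$ is continuous, Hartogs' lemma gives $\limsup_{t\to-\infty}\sup(u_t-b_t-v)\le0$. Hence $\osc(u_t-v)\to0$, and in particular $\omega(s)/|s|\to f^*\omega_B$.

\medskip\noindent
\textbf{Step 2: existence.} Let $v$ solve \eqref{ke}. For $a\ll0$, choose a smooth $\theta_B$-psh function $g$ uniformly close to $v$. By Yau's theorem there is a smooth $u_a$ with
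\[
\MA_a(u_a)=\mathrm{const}\cdot e^{-g}\mu .
\]
By Lemma \ref{MA} on $B$, we can take $g$ so close to $v$ that $\osc(u_a^\flat-v)\le e^a$. Then $\DD(u^\flat_a)\le\min\DD+e^a$. By Proposition \ref{descent}, $u_a$ is within $Ce^{ca}$ of $v$ in $L^1$, up to a constant.

Let $u$ be the solution starting from $u_a$. The initial Ricci form is $\theta+dd^cg\ge0$, so $R\ge0$ at all times. Also, $h_a$ and $\osc u_a$ are bounded independently of $a$.

Choose $A_0\ge\osc u_a$, independent of $a$, so large that the following holds: every $\theta_t$-psh function $w$ with $\|w-v\|_{L^1}\le1$ and $w\ge v-1$ has $\osc w\le A_0$. We claim that there is $t_*$, independent of $a$, such that $\osc u_t\le A_0$ on $[a,t_*]$.

Suppose that this bound holds on $[a,T]$, with $T\le t_*$. By Lemma \ref{barrier}(1), $\osc u_t\le A_1$ on $[a,T+2]$. By Lemma \ref{est}, the solution is $A_2$-bounded on $[a,T+1]$. Near the initial time, the upper bound for $h$ comes from the bound for $h_a$ and $\dot h\le C$, and the lower bound comes from later time averages as before. The constants $A_1$ and $A_2$ depend only on $A_0$ and $v$. Proposition \ref{ding} and Lemma \ref{min} give
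\[
\int_a^t\|\dot u-\LL(u)\|_{L^2}^2\,dt'\le Ce^{ct},\qquad a\le t\le T+1 .
\]
As in Step 1, \eqref{rate} and \eqref{lower} follow on $[a,T+1]$, with $C$ independent of $a$ and $T$. Choose $t_*$ so that $Ce^{c(t_*+1)}\le1$. Then $\osc u_t\le A_0$ on $[a,T+1]$, and the claim follows by induction.

Now normalize each solution by $\sup u_{t_*}=0$, and let $a\to-\infty$. On every compact subinterval of $(-\infty,0]$, the forms $\theta_t$ are uniformly K\"ahler and the potentials are uniformly bounded. The standard interior estimates for \eqref{flow} bound all derivatives. A subsequence converges smoothly to an ancient solution which satisfies \eqref{rate} for $t\le t_*$. Its backward limit is $f^*\omega_B$.

\medskip\noindent
\textbf{Step 3: uniqueness.} Let $u$ and $u'$ be ancient solutions with backward limit $f^*\omega_B$. Both are klt at infinity, so Step 1 applies to them. By \eqref{rate} and Lemma \ref{MA}(2),
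\[
\osc(u_t-u'_t)\le Ce^{ct}.
\]
Choose $L\ge2$ so that the constant of Proposition \ref{growth} satisfies $C_0<e^{cL}$. Since $\osc(u_t-v)$ and $\osc(u'_t-v)$ tend to zero, that proposition applies on all sufficiently early time intervals. Thus, for $t\ll0$ and every $j\ge1$,
\[
\osc(u_t-u'_t)\le C_0^j\osc(u_{t-jL}-u'_{t-jL})\le C\,(C_0e^{-cL})^j .
\]
Letting $j\to\infty$, we see that the metrics agree for $t\ll0$. By forward uniqueness they agree for all $t$.
\end{proof}

\subsection{Geometry at infinity}

\begin{proof}[Proof of Theorem \ref{geom}]
By Step 1 above, the restrictions of $u$ to time intervals of fixed length tending to $-\infty$ converge to $v$. So Lemma \ref{conv} and Proposition \ref{heat} apply. Part 1 follows from \eqref{rate} and Lemma \ref{est}. Here $R>0$ by the strong maximum principle, since $R\ge0$ and $\int R\,\omega^n>0$.

For part 2 we recover distances from the gradient estimate for the heat flow, as in the theory of RCD spaces \cite{AGS}. Let $d_B$ be the length metric of $(B^\circ,\omega_B)$. Let $t_i\to-\infty$, let $d_i$ be the distance of $\omega_{t_i}$, and let $x_i,y_i$ converge to points of $X^\circ$ lying over $b,b'$. We claim that
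\begin{equation}\label{dist}
d_i(x_i,y_i)\longrightarrow d_B(b,b').
\end{equation}
By Lemma \ref{conv}(3), the functions $d_i(x_i,\cdot)$ subconverge to a $1$-Lipschitz function on $B^\circ$ which vanishes at $b$. This gives $\limsup d_i(x_i,y_i)\le d_B(b,b')$.

For the opposite inequality, put $g=\min(d_B(b,\cdot),d_B(b,b'))$. By smoothing and using the cut-off functions $\chi_j$, we find uniformly bounded $g_j\in C_c^\infty(B^\circ)$ which converge to $g$ locally uniformly and satisfy
\[
\varepsilon_j:=\int_B(|\nabla g_j|_{\omega_B}^2-1)_+\,d\nu\longrightarrow0 .
\]
Fix $0<\tau\le1$, and measure time from $t_i-\tau$. Put $w_i=P^i_\tau g_j$ and $F_i=|\nabla g_j|^2_{\omega^i_0}$. Since $\square|\nabla w|^2\le0$ for solutions of the heat equation, $|\nabla w_i|^2\le P^i_\tau F_i$. By Lemma \ref{conv}(2) and Proposition \ref{heat},
\[
P^i_{\tau/2}F_i\longrightarrow P_{\tau/2}|\nabla g_j|^2_{\omega_B}\quad\text{in }L^1 .
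\]
Applying Lemma \ref{est}(4) to $(P^i_tF_i-1)_+$ on $[\tau/2,\tau]$, we obtain
\[
\limsup_i\sup_X|\nabla w_i|^2\le1+C_\tau\varepsilon_j .
\]
This bound holds on all of $X$, including the singular fibers. Since $w_i\to P_\tau g_j$ locally uniformly on $X^\circ$,
\[
|P_\tau g_j(b)-P_\tau g_j(b')|\le(1+C_\tau\varepsilon_j)^{1/2}\liminf_id_i(x_i,y_i).
\]
Let $j\to\infty$ and then $\tau\to0$. This proves \eqref{dist}.

Thus the distances converge uniformly on compact subsets of $X^\circ$. By Lemma \ref{est}(3), for every $r>0$ there is $\eta>0$ such that $\{|\sigma|\ge\eta\}$ is $r$-dense in $(X,\omega_t)$ for all $t\le-1$. By \eqref{dist}, its image is $r$-dense in $(B^\circ,d_B)$. This proves part 2.

For part 3, suppose first that $m<n$. Let $\chi\in C_c^\infty(B^\circ)$, and put $q=\chi^2\tr_{\omega_t}f^*\omega_B$. The Schwarz lemma computation and the bound $\tr_{\omega_t}\theta\le C$ give $\square q\le C_\chi$. So $q(t)$ is at most $C_\chi\tau$ plus the heat evolution of $q(t-\tau)$. By Lemma \ref{conv}(2) and Proposition \ref{heat}, this evolution converges locally uniformly to $P_\tau(m\chi^2)$. Letting $\tau\to0$, we get
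\[
\tr_{\omega_t}f^*\omega_B\le m+o(1)
\]
locally uniformly on $X^\circ$. The elementary symmetric mean inequality then gives
\[
\binom nm f^*\omega_B^m\wedge\omega_t^{n-m}\le(1+o(1))\,\omega_t^n=(1+o(1))\,V_te^{-v}\mu .
\]
The conditional measure $\mu_b$ of $\mu$ on $X_b$ is the normalized Ricci-flat volume form, because $\theta|_{X_b}=0$. So the last inequality says that the normalized volume form of $\omega(s)|_{X_b}$ is at most $(1+o(1))\mu_b$. Both measures have mass one, so the densities converge in $L^1$. By Lemma \ref{MA} on $X_b$, the potentials converge uniformly.

If $m=n$, the bounds for $h$ and $\tr_{\omega_t}\theta$ make $\omega_t$ locally uniformly equivalent to $\theta$ on $X^\circ$. Interior estimates give smooth convergence there. In this case $V_t$ is bounded above and below. So Lemma \ref{est}(2) and $R\ge0$ bound Perelman's $\boldsymbol\mu$-entropy of $\omega(s')$ from below, at scales comparable to $|s'|$. By monotonicity,
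\[
\boldsymbol\mu(\omega(s),\tau)\ge\boldsymbol\mu(\omega(s'),\tau+s-s'),
\]
and letting $s'\to-\infty$ gives a lower bound at every scale $\tau$.

Part 4 follows as in \cite{ToZ}. A contracted rational curve has degree zero against $c_1$, so its area does not depend on $s$. The Gauss equation and the Gauss--Bonnet formula on its normalization bound $\sup|\Rm|$ from below by a constant times the inverse of this area.
\end{proof}

\subsection{The stable case}

\begin{proof}[Proof of Theorem \ref{attract}]
We claim that for every $A$ there is $A'$, independent of $a$, such that
\begin{equation}\label{trap}
\osc u_a\le A\quad\Longrightarrow\quad\osc u_t\le A'\ \text{ on }[a,0].
\end{equation}
By Lemma \ref{barrier}(1), it suffices to prove this on $[a,t_*]$ for some $t_*$ depending only on $A$. Let $L=L(2)$ be given by Lemma \ref{barrier}(2); we may take $L=\log3>1$. By Lemmas \ref{barrier} and \ref{est}, $\osc u_t\le A_1$ on $[a,a+L+3]$ and $\DD(u^\flat_{a+1})\le M_1$.

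By coercivity, every $v$ with $\DD(v)\le M_1+1$ lies in some fixed $\mathcal K_M$, up to a constant. By the theorem of Demailly--Koll\'ar and Lemma \ref{barrier}(2), there are $\varepsilon$ and $A_2$ with the following property: if $u_t$ is within $\varepsilon$ of $\mathcal K_M$ in $L^1$, up to a constant, then $\osc u_{t+L}\le A_2$. Put $A'=\max(A_1,A_2)$.

Suppose that $\osc u_t\le A'$ on $[a,T]$, where $a+L+3\le T\le t_*$. Then the solution is $C(A')$-bounded on $[a+1,T]$. If $t_*$ is sufficiently negative, Propositions \ref{ding} and \ref{descent} show that, on this interval, $\DD(u^\flat_t)\le M_1+1$ and $\|u_t-u^\flat_t\|_{L^1}\le\varepsilon$. Hence $\osc u_t\le A'$ on $[T,T+1]$. This proves \eqref{trap}.

If an ancient solution has a klt backward limit, then Lemma \ref{barrier}(2) gives times $a_i\to-\infty$ at which $\osc u_{a_i}$ is bounded. By \eqref{trap}, its potentials have bounded oscillation at all times. So it is klt at infinity.

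Now write $\chi=\theta+dd^cg$. The solution with $\omega(-T)=\omega_0+T\chi$ has $u_a=(1-e^a)g$, where $a=-\log(1+T)$. By \eqref{trap} and interior estimates, every sequence $T_i\to\infty$ has a subsequence along which these solutions converge smoothly to an ancient solution with bounded $\osc u_t$. By Theorem \ref{main}, the limit emerges from a twisted K\"ahler--Einstein metric. In particular, such a metric exists. If it is unique, then the limit does not depend on the sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
In part 1, $f$ is a crepant resolution of a Fano variety $B$ with canonical singularities, and \eqref{ke} is the K\"ahler--Einstein equation on $B$. It has a solution if and only if $B$ is K-polystable \cite{Berm2,LXZ}. So the assertion follows from Theorem \ref{main}.

In part 2, if $\ell>d/2$, then \eqref{ke} has exactly one solution, by Proposition \ref{curve}, Theorem \ref{attract} and Proposition \ref{uniqueKE}. If $\ell<d/2$, it has none, by Proposition \ref{curve} and Lemma \ref{min}. We conclude by Theorem \ref{main}.

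In part 3, $f$ is the elliptic fibration and $d=1$. The reduced fibers, of types $I_k$, $II$, $III$ and $IV$, have log canonical thresholds $1$, $5/6$, $3/4$ and $2/3$. The fibers of types $IV^*$, $III^*$ and $II^*$ have thresholds $1/3$, $1/4$ and $1/6$. So part 3 follows from part 2.
\end{proof}

\end{document}
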